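\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Inf}{Inf}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title{Almost every simplicial complex is a wedge of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniformly random simplicial complex on $2m$ vertices has about as many middle-dimensional faces as a hypertree, so it lies at the critical density where enormous torsion is expected. We prove that nevertheless, with probability tending to $1$, its homology has no torsion at any prime. We deduce that almost every simplicial complex is homotopy equivalent to a wedge of spheres, and that almost every squarefree monomial ideal has Betti numbers independent of the characteristic. We also show that in the middle-dimensional Linial--Meshulam process, which has $N=\binom{2m}{m}$ steps, torsion is confined to a window of $N^{1/2-c}$ steps. A main ingredient is a classification of the cycles and cocycles with small support over all fields simultaneously.
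\end{abstract}

\section{Introduction}

Given $Y\subset\binom{[n]}{m}$, consider the complex with complete $(m-2)$-skeleton and top faces $Y$. It is a hypertree if $|Y|=\binom{n-1}{m-1}$ and its $(m-2)$nd integral homology group is finite. Kalai~\cite{Kal} discovered that this group can be huge. In the Linial--Meshulam process, where random faces are added one at a time, experiments show a short burst of huge torsion at the homological phase transition~\cite{KLNP}. For fixed dimension, \L uczak and Peled~\cite{LuP} conjectured that there is no torsion away from this transition. Cocycles with small support play a central role in such questions. For $2$-dimensional determinantal hypertrees they were classified by M\'esz\'aros~\cite{Mes}, and Jung~\cite{Jung} then proved the Cohen--Lenstra law at odd primes.

The same critical phenomenon governs the most basic random complex of all. Let $\cK_n$ be uniform among all simplicial complexes on $[n]$, that is, among all families closed under taking subsets. Korshunov~\cite{Kor} showed that, up to sparse defects, $\cK_n$ consists of a complete skeleton and a uniformly random subset $Y$ of a middle layer. Markstr\"om and Pinto~\cite{MP} used this to study the topology of $\cK_n$, and bounded its top Betti number from below by counting empty simplices.

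If $n=2m$ and $N=\binom{n}{m}$, then a hypertree has exactly $N/2$ top faces, while $|Y|=N/2+O(\sqrt N)$. Thus, to decide whether $\cK_n$ has torsion, one must locate the phase transition with an error of $o(\sqrt N)$. It is not enough to do so for each fixed field, since primes exponentially large in $N$ may divide the order of the torsion.

\begin{theorem}\label{thm1}
As $n\to\infty$, with probability tending to $1$,
\begin{enumerate}[(a)]
\item $\cK_n$ is homotopy equivalent to a wedge of spheres;
\item every induced subcomplex of $\cK_n$ has torsion-free integral homology.
\end{enumerate}
\end{theorem}

By Hochster's formula~\cite{Hoc}, part (b) says that the multigraded Betti numbers of almost every squarefree monomial ideal do not depend on the field. The substance of Theorem~\ref{thm1} is the critical case of even $n$. For odd $n$, the density is not critical, and we obtain this case by adding a vertex.

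A \emph{circuit} is a minimal nonempty support of a top-dimensional cycle. It is \emph{elementary} if it is the boundary of a simplex, or of two simplices glued along a facet.

\begin{theorem}\label{thm2}
There is a $c>0$ with the following property. Let $n=2m$ and $N=\binom nm$, and let $Y(t)$ consist of the first $t$ members of $\binom{[n]}m$ in a uniformly random order. With probability tending to $1$,
\begin{enumerate}[(a)]
\item for all $t\le N/2-N^{1/2-c}$ and over all fields, every circuit in $Y(t)$ is elementary;
\item for all $t$ with $|t-N/2|\ge N^{1/2-c}$, the complex determined by $Y(t)$ has torsion-free integral homology.
\end{enumerate}
\end{theorem}

The proofs study the \emph{shadow} of $Y$, the set of faces that complete a cycle (compare~\cite{LiP}). In Section~\ref{secbd}, we show that it has small edge boundary. In Section~\ref{secgap}, we deduce that every circuit is elementary or has size $N^{1-o(1)}$. In Section~\ref{secall}, we prove that the shadow is almost empty or almost everything, even after a small tilt of the measure. Tilting lets us handle all primes at once in Section~\ref{sector}.

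We borrow several ideas. Lemma~\ref{crude} follows the argument of Kudekar et al.~\cite{Kud} for symmetric codes. See~\cite{RM} for recent work on the width of the analogous transition for Reed--Muller codes. Reading a support off a space of syndromes goes back to Metzner and Kapturowski~\cite{MK}, and the sampling in Lemma~\ref{gap} is in the style of Sapozhenko~\cite{Sap}. Lemma~\ref{noise} is a variant of an inequality of Talagrand~\cite{Tal93}, proved by Ledoux's semigroup method~\cite{Led}. Sprinkling combined with a bound on the number of torsion primes was used by Hoffman, Kahle and Paquette~\cite{HKP}.

\section{Preliminaries}

Let $E=\binom{[n]}m$ and $N=|E|$, where $0.4n\le m\le 0.6n$ and $m$ is large. Sets of size $m-1$, $m$ and $m+1$ are called \emph{ridges}, \emph{faces} and \emph{cofaces}. The random set $Y_p$ contains each face independently with probability $p$. Unless stated otherwise, we work over a fixed field, and all estimates are uniform in this field.

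For $Y\subset E$, let $\nu(Y)$ be the dimension of the space of cycles supported in $Y$, and let $\rk Y=|Y|-\nu(Y)$. Then $\rk E=mN/n$. Let $\cl Y$ be the set of faces whose boundary is spanned by the boundaries of the faces in $Y$, and let $\cyc Y$ be the union of the circuits in $Y$. The shadow is
\[F(Y)=\{e\in E: e\in\cl(Y-e)\},\qquad\text{so}\qquad 1_{F(Y)}=1_{\cl Y}+1_{\cyc Y}-1_Y.\]
We write $F_e$ and $Y_e$ for the indicators of $e\in F$ and $e\in Y$, and $\Delta_bg(Y)=g(Y+b)-g(Y-b)$.

Let $Y^\vee=\{[n]\setminus e:e\in E\setminus Y\}$. Alexander duality gives
\begin{equation}\label{dual}
\nu(Y^\vee)=\rk E-\rk Y,\qquad F(Y^\vee)=F(Y)^\vee .
\end{equation}
For a prime $q$, let $t_q(Y)=\nu_{\mathbb F_q}(Y)-\nu_{\mathbb Q}(Y)\ge0$. The complex determined by $Y$ has $q$-torsion if and only if $t_q(Y)>0$. We have $t_q(Y)=t_q(Y^\vee)$, and changing one face changes $t_q$ by at most $1$. By Hadamard's inequality, $t_q(Y)>0$ for at most $N^2$ primes. If all circuits of $Y$ over $\mathbb F_q$ are elementary, then all cycles lift to $\mathbb Z$, so $t_q(Y)=0$.

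Two faces are adjacent if they share a ridge. Let $\cS_t(e)$ be the sphere of radius $t$ around $e$ in this graph, let $A$ be its random walk operator, and let $\cE(G)=\langle 1_G,(I-A)1_G\rangle$ be the normalized edge boundary of $G\subset E$. Changing one face of $G$ changes $\cE(G)$ by at most $1$.

The eigenvalues of $A$ are $1-\frac{k(n+1-k)}{m(n-m)}$, with multiplicities $\binom nk-\binom n{k-1}$. Hence the projection $\Pi_\delta$ onto the eigenvalues at least $1-\delta$ has rank $D_\delta\le\binom{n}{\lfloor\delta n/2\rfloor}$. By transitivity, its entries have absolute value at most $D_\delta/N$. Also,
\begin{equation}\label{spec}
\cE(G)\ge\delta\|1_G-\Pi_\delta 1_G\|_2^2 .
\end{equation}
It follows that for every $\beta>0$ there is a $\delta>0$ such that $|G|\le N^{1-\beta}$ implies
\begin{equation}\label{sse}
\langle 1_G,A^t1_G\rangle\le\big((1-\delta)^t+N^{-\beta/2}\big)|G|\qquad\text{and}\qquad \cE(G)\ge\delta|G|/2 .
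\end{equation}

\begin{lemma}\label{margin}
For all $G\subset E$, we have $\rk G\ge\frac mn|G|+\frac15\cE(G)$.
\end{lemma}
\begin{proof}
Fix distinct vertices $v,w$. Take all faces of $G$ that contain $v$, and all $e\in G$ with $w\in e$, $v\notin e$ and $e-w+v\notin G$. A face of the second kind is the only chosen face containing $e-w$, and the faces of the first kind are independent. So the chosen faces are independent. Now average over $v,w$.
\end{proof}

\begin{lemma}\label{crude}
Uniformly in $p$, we have $\E\nu(Y_p)\le\big((p-m/n)^++o(1)\big)N$.
\end{lemma}
\begin{proof}
Let $h(p)=\P(e\in F(Y_p))$. Then $\frac{d}{dp}\E\nu(Y_p)=Nh(p)$, so $\int_0^1h=1-m/n$. If $n\ne2m$, the stabilizer of $e$ has orbits of size $\Omega(n)$ on the other faces. For $p\in[\varepsilon,1-\varepsilon]$, the influences of a monotone Boolean function have bounded sum of squares, so those of $F_e$ are $O_\varepsilon(n^{-1/2})$. Talagrand's inequality~\cite{Tal94} then gives $h'\ge c_\varepsilon h(1-h)\log n$. Thus $h$ is $o(1)$-close in $L^1$ to a step function, and the step must be at $m/n+o(1)$. If $n=2m$, bound $\nu$ by the sum of its values on the link and on the deletion of a vertex.
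\end{proof}

A circuit is connected, and no ridge lies in exactly one of its faces. We call it \emph{short} if its size is at most $m^{3/2}$, and \emph{long} otherwise.

\begin{lemma}\label{short}
Let $s\le m^{3/2}$.
\begin{enumerate}[(a)]
\item Each face of a circuit $S$ of size $s$ lies in a coface with at most $4s/m$ facets outside $S$.
\item Over all fields together, there are at most $Ne^{o(s)}$ circuits of size $s$.
\item Every circuit of size at most $2.5m$ is elementary.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $e\in S$. For $w\notin e$, let $d_w$ count the $v\in e$ with $e-v+w\in S$. Then $\sum d_w\ge m$. If $e-v+w\in S$ and $e-v'+w\notin S$, then the ridge $e-v-v'+w$ lies in a face of $S\cap\cS_2(e)$. Each such face arises at most four times. Hence $m(m-\max d_w)\le\sum d_w(m-d_w)\le4s$, which proves (a).

Call the cofaces in (a) heavy. Two cofaces share at most one facet, so $\lceil2s/m\rceil$ heavy cofaces would cover more than $s$ faces of $S$. Thus there are $O(s/m)$ heavy cofaces. They are connected by steps of length at most $2$, and $S$ is determined by them and their missing facets. This leaves $Nn^{O(s^2/m^2)}$ possibilities, which proves (b).

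If $s\le2.5m$, the same count allows at most two heavy cofaces. The cycles supported on the facets of two cofaces are spanned by the two boundaries, which proves (c).
\end{proof}

By (a), if every neighbor of $e$ belongs to $Y$ with conditional probability at most $0.51$ given the rest of $Y$, then
\begin{equation}\label{shortprob}
\P(e\text{ lies in a short circuit of }Y+e)\le0.52^m .
\end{equation}

Let $S$ be a union of long circuits, and let $s=|S|$. Fix a maximal subset $B\subset S$ with pairwise distances at least $3$, and call it the \emph{backbone} of $S$. Then $S$ lies in the $2$-neighborhood $\cR(B)$ of $B$, and $|\cR(B)|\le n^4s$. Each face of $S$ has at least $m$ neighbors in $S$, so $|B|\le s/m$. Under steps of length at most $5$, the set $B$ has at most $sm^{-3/2}$ components. So, given $s$,
\begin{equation}\label{backbone}
\text{the number of possible backbones is at most }\exp\big(O(s/\sqrt m)\big).
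\end{equation}

Finally, we put the boundary matrix in block triangular form. Fix a constant $i\ge2$ and an ordering of the vertices. The \emph{tail} of a face or ridge is the set of its last $m-i$ vertices. If $j$ vertices precede a tail $T$, then the faces with tail $T$ form a copy $W_T$ of $\binom{[j]}i$, called a \emph{window}. The ridges with tail $T$ form a copy $R_T$ of $\binom{[j]}{i-1}$.

List the tails by decreasing sum of positions. Then a ridge of $R_T$ lies only in faces of $W_T$ and of earlier windows, and the diagonal block $\partial_T$ is the boundary map of $\binom{[j]}i$. We write $G_T=G\cap W_T$, and $\nu_T,\rk_T,\cE_T$ for the quantities computed within this block. The \emph{syndrome} at $T$ of a chain $z$ supported on earlier windows is $(\partial z)|_{R_T}$.

Under a random ordering, the window of a given face $e$ has $j\ge t$ if and only if at most $i$ of the first $t$ vertices lie in $e$. Suppose that $0<\alpha<1$ and $|m/n-1/2|\le\alpha/20$. For fixed $\alpha,k$, large $i$ and $t\ge4i$, Hoeffding's inequality gives
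\begin{equation}\label{jtail}
\E\big[j^k;\,|j-2i|>\alpha i\big]\le e^{-\Omega(i)},\qquad\P(j\ge t)\le e^{-t/40}.
\end{equation}

\section{The shadow has small boundary}\label{secbd}

For a random set $Y$, let $p_b=\P(b\in Y\mid Y-b)$. For every function $g$,
\begin{equation}\label{parts}
\E[g\,(Y_b-p_b)]=\E[p_b(1-p_b)\Delta_bg].
\end{equation}

\begin{lemma}\label{smooth}
For every $\varepsilon>0$ there is a $c>0$ such that the following holds for all large $m$. Let $|m/n-1/2|\le c$ and $|p-1/2|\le c$. Let $Z\subset E$, and let $Y$ be a random set with $|p_b-p|\le m^{-0.1}$ for all $b\notin Z$. Let $\mathcal C$ be a family of long circuits, and let $\cH$ be a decreasing event. Put
\[F=\{e: e\in C\subset Y+e\text{ for some }C\in\mathcal C\}\]
on $\cH$, and $F=\emptyset$ otherwise. Then
\[\E\,\cE(F)\le\varepsilon\Phi,\qquad\text{where}\quad\Phi=\E|F|+m|Z|+m\Inf(\cH)+e^{-m},\]
and $\Inf(\cH)$ is the expected number of faces outside $Z$ that are pivotal for $\cH$.
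\end{lemma}

The idea is that earlier windows almost predict a set $G$ with $F\cap Y\approx G\cap Y$ and $\rk G\lesssim|F\cap Y|$. Only half of a predictable set can lie in $Y$, so Lemma~\ref{margin} forces $G$ to have small boundary.

\begin{proof}
Choose $\alpha$ small, then $i$ large, and let $c=\alpha/20$. Order the vertices randomly, independently of $Y$. A window is \emph{typical} if $|j-2i|\le\alpha i$. Let $f_e(Y)$ indicate that $e\in C\subset Y+e$ for some $C\in\mathcal C$.

\emph{Step 1: $F_T$ hardly depends on $Y_T$.} Let $j_0=(\log\log m)^2$ and $M=j_0^i$, so that $3^M=m^{o(1)}$. If $j\le j_0$, $W_T\cap Z=\emptyset$ and $Y\cup W_T\in\cH$, let
\[F_T^-=\{e\in W_T:f_e(Y\setminus W_T)=1\}.\]
Otherwise let $F_T^-=\emptyset$. Then $F_T^-\subset F_T$, and $F^-_T$ is determined by $Y\setminus W_T$. We claim that
\begin{equation}\label{static}
\E|F\setminus F^-|\le\Phi/\log^2m .
\end{equation}
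Windows with $j>j_0$ contribute at most $e^{-j_0/40}\E|F|$. The other windows meeting $Z$ contribute at most $M|Z|$. In each remaining window, every pattern has conditional probability at least $3^{-M}$ given the outside. So the case $Y\in\cH$, $Y\cup W_T\notin\cH$ contributes at most $M3^M\Inf(\cH)$. For the same reason, after averaging over the ordering, the rest is at most
\[M3^M\sum_e\sum_{t=1}^i\frac1{|\cS_t(e)|}\sum_{b\in\cS_t(e)\setminus Z}\E\big[1_\cH(Y+b)\Delta_bf_e\big].\]
By \eqref{parts}, the last expectation is at most $5\E[F_e(Y_b-p_b)]+5\P(b\text{ is pivotal for }\cH)$. Each of these spheres has at least $m^2/2$ faces. By Azuma's inequality, the sum of $Y_b-p_b$ over $\cS_t(e)\setminus Z$ exceeds $3m^{-0.1}|\cS_t(e)|$ with probability at most $e^{-m^{1.7}}$. This proves \eqref{static}.

\emph{Step 2: The prediction.} Let $S=F\cap Y$, which is a union of long circuits. In each typical window, choose a uniformly random basis $Y_T^\circ$ of $Y_T$ for $\partial_T$. In the other windows, let $Y_T^\circ=\emptyset$. Put $P=S\setminus Y^\circ$.

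Consider a typical window avoiding $Z$. Given the outside, the law of $Y_T$ is within a factor $1+o(1)$ of the product law. By Lemma~\ref{crude} and symmetry, each of its faces lies in $Y_T\setminus Y_T^\circ$ with conditional probability at most $\alpha$. With \eqref{jtail} and \eqref{static}, this gives
\begin{equation}\label{seeds}
\E|P|\le2\alpha\Phi .
\end{equation}

Let $V_T$ be the space of chains supported on the part of $S$ before $W_T$ whose boundary vanishes on all ridges before $R_T$. Let $\Sigma_T$ be the space of their syndromes, and define
\[G_T=\{e\in W_T:\partial_Te\in\Sigma_T\}.\]
If $e\in F_T^-\cap Y$, then some circuit in $S$ meets $W_T$ exactly in $e$. Hence
\begin{equation}\label{contain}
F_T^-\cap Y\subset G_T .
\end{equation}
Let $c_T$ be the dimension of $\Sigma_T$ modulo the span of $\partial_TS_T$. On passing the window $T$, the dimension of $V_T$ changes by $\nu_T(S_T)-c_T$. Since $\nu_T(S_T)\le|P_T|$, we get
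\begin{equation}\label{cuts}
\sum_Tc_T\le|P|,\qquad \dim\Sigma_T\le|S_T|+c_T,\qquad\rk_T(S_T\cup G_T)\le|S_T|+c_T .
\end{equation}
Let $G$ be the union of the $G_T$ over typical windows, and let $J=(G\cap Y^\circ)\setminus S$. The set $J_T\cup(S_T\setminus P_T)$ is independent, so $|J_T|\le c_T+|P_T|$. Thus $|J|\le2|P|$. Moreover, $|G|\le3\sum_T\dim\Sigma_T\le6|S|$ by Lemma~\ref{margin}, and at most $2|S|$ windows have $G_T\ne\emptyset$.

\emph{Step 3: Only half of $G$ lies in $Y$.} Fix the ordering, a size $s$ and a possible backbone $B$. We build a random set $\tilde S$ window by window. From the part already built, compute $\tilde G_T$ as in Step 2. Start from $\tilde G_T\cap Y_T^\circ$, and flip each $e\in W_T$ independently with probability
\[w(e)=\begin{cases}\alpha&\text{if $e\in\tilde G_T$ and the window is typical},\\ \alpha/|W_T|&\text{if $e\in\tilde G_T$ and the window is not typical},\\ n^{-5}1_{\cR(B)}(e)&\text{otherwise.}\end{cases}\]
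The result is $\tilde S_T$. Let $\tilde G$ be the union of the $\tilde G_T$ over typical windows, let $\lambda=\sqrt\alpha$, and put
\[\mathcal M(\tilde S)=\exp\Big(\lambda|(\tilde G\cap Y)\setminus Z|-\lambda(\tfrac12+2c+\lambda)|\tilde G|\Big).\]
As $\tilde G_T$ depends only on earlier windows, $\E\mathcal M(\tilde S)\le1$.

When $s=|S|$ and $B$ is the backbone of $S$, let $\pi$ be the conditional probability that $\tilde S=S$ given $Y,Y^\circ$. The required flips lie in $J\cup P\cup(F\setminus F^-)$. By \eqref{contain}, those outside all the $G_T$ lie in $F\setminus F^-$. Along this run, $\sum w(e)=O(\alpha|S|)$. Using $\log|W_T|\le j$ together with \eqref{jtail}, \eqref{static} and \eqref{seeds}, we get
\[\E\log(1/\pi)=O(\alpha\log(1/\alpha))\Phi.\]
Sum the inequalities $\E\mathcal M(\tilde S)\le1$ over $(s,B)$ with weights $\exp(-sm^{-0.4})$. Either $s=0$ or $s>m^{3/2}$, so \eqref{backbone} gives
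\[\E\big[\exp(-|S|m^{-0.4})\,\pi\,\mathcal M(S)\big]\le1+e^{-m^{1.05}} .\]
Apply Jensen's inequality, average over the ordering and divide by $\lambda$. We obtain
\begin{equation}\label{half}
\E|G\cap Y|\le\tfrac12\E|G|+O(\alpha^{1/3})\Phi .
\end{equation}

\emph{Step 4: Conclusion.} From now on, sums run over typical windows. By Lemma~\ref{margin}, \eqref{cuts} and \eqref{contain},
\[(\tfrac12-\alpha)|G|+\tfrac15\sum\cE_T(G_T)\le|S|+|P|\le|G\cap Y|+|F\setminus F^-|+2|P|.\]
So \eqref{half} gives $\E\sum\cE_T(G_T)=O(\alpha^{1/3})\Phi$.

Let $e\in F_T^-$ and $e'\in W_T\setminus F_T^-$ be adjacent. Given the outside, both lie in $Y^\circ$ with probability at least $1/5$. In that case $e\in G_T$, and either $e'\notin G_T$ or $e'\in J\cup(F\setminus F^-)$. Therefore
\[\tfrac15\E\sum\cE_T(F_T^-)\le\E\Big[\sum\cE_T(G_T)+|J|+|F\setminus F^-|\Big]=O(\alpha^{1/3})\Phi .\]
By \eqref{static}, the same bound holds with $F$ in place of $F^-$. Finally, the average of $\sum\cE_T(F_T)$ over the ordering equals $\P(|j-2i|\le\alpha i)\,\cE(F)\ge\cE(F)/2$.
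\end{proof}

\section{Cycles with small support}\label{secgap}

\begin{lemma}\label{smallset}
For every $\beta>0$ there is a $c\in(0,0.01)$ such that, if $m$ is large, $|m/n-1/2|\le c$ and $|Q|\le N^{1-\beta}$, then $\E\nu(Q\cap Y_{1/2+c})\le0.6^m|Q|$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{smooth} to the long circuits contained in $Q$, with $Z=\emptyset$, trivial $\cH$, and $\varepsilon=\delta/4$ for the $\delta$ in \eqref{sse}. Since $F\subset Q$, we get $\E|F|\le e^{-m}$. Now use \eqref{shortprob} and $\nu\le|\cyc|$.
\end{proof}

From now on, $n=2m$ unless stated otherwise. Let $\gamma=10^{-5}$. A circuit is \emph{giant} if its size exceeds $N^{1-\gamma}$.

\begin{lemma}\label{gap}
There is a $c_1>0$ such that for large $m$, $p\le1/2+c_1$ and $m^{3/2}<s\le N^{1-\gamma}$,
\[\P(Y_p\text{ contains a circuit of size $s$ over some field})\le e^{-c_1s}.\]
\end{lemma}
\begin{proof}
We will choose an absolute constant $c$ and then a large constant $i$. We show that with probability $1-e^{-\Omega_i(s)}$, the set $Y^+=Y_{1/2+c}$ contains at most $\exp(O(s\log i/i))$ such circuits. If $p\le1/2+c/2$, each of them survives the thinning of $Y^+$ to $Y_p$ with probability at most $(1-c/2)^s$. For large $i$, this proves the lemma.

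\emph{Step 1: Containers.} Let $S$ be a circuit of size $s$ with backbone $B$. Let $\kappa=i^{-10}$ and
\[\rho_S(e)=\sum_{t=1,2}\frac{|S\cap\cS_t(e)|}{|\cS_t(e)|}.\]
Sample $S$ at rate $m^{-1/4}$. By the Chernoff bound, there is an $S_0\subset S$ of size at most $2sm^{-1/4}$ such that $\hat\rho=m^{1/4}\rho_{S_0}$ satisfies $\hat\rho\ge\rho_S/4$ wherever $\rho_S\ge m^{-1/2}$. Let $Q=\{\hat\rho\ge\kappa/4\}$. Then $\sum\hat\rho\le4s$, $|Q|\le16s/\kappa$, and $\rho_S<\kappa$ outside $Q$.

Order the vertices randomly. For a set $X$, let $\overline X$ be obtained by adding, for each $e\in X$, the neighbors of $e$ in its window. Let $U$ be the set of $e\in S\setminus Q$ whose window contains another face of $S$ within distance $2$ of $e$. Since $\P(e\in U\mid j)\le j^4\rho_S(e)$, we have $\E|\overline U|=O(i^6\kappa s)$. Put $w=\hat\rho+n^{-4}1_{\cR(B)}$, so that $\sum w\le5s$. The same estimate gives
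\[\E\sum_{e\in U}\log\frac1{\kappa w(e)}=O\big(i^4\kappa\log(1/\kappa)s\big)+o(s).\]

Next, take $e$ uniform in $Q$, and $e'$ uniform in the window of $e$. Condition on $j$, with $|i/j-1/2|\le0.01$. The distance $t$ between $e$ and $e'$ is at least $i/4$ with probability $1-e^{-\Omega(i)}$. Given $t$, the face $e'$ is uniform in $\cS_t(e)$, where a $t$-step random walk from $e$ ends with probability $1-o(1)$. Thus \eqref{sse} gives $\E(|Q_T|/|W_T|)\le e^{-2\beta i}$ for an absolute constant $\beta>0$.

Let $c$ be given by Lemma~\ref{smallset} for $\beta/4$. Call a window \emph{good} if $|i/j-1/2|\le c$ and $|\overline Q_T|\le|W_T|^{1-\beta/4}$. We have $|\overline Q_T|\le j^2|Q_T|$. By Markov's inequality and \eqref{jtail}, the expected number of faces of $\overline Q$ in bad windows is at most $e^{-\Omega(i)}|Q|$. Hence, for large $i$, some ordering satisfies
\begin{equation}\label{order}
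\sum_{T\text{ bad}}|\overline Q_T|\le\frac si,\qquad|\overline U|\le\frac si,\qquad\prod_{e\in U}\kappa w(e)\ge e^{-s/i}.
\end{equation}
There are $e^{o(s)}$ choices for $B$, $S_0$ and the ordering. Given these, the number of choices for $U$ is at most $e^{s/i}\prod_e(1+\kappa w(e))\le e^{2s/i}$.

For fixed $B$, $S_0$ and ordering, consider $\sum_{T\text{ good}}\nu_T(\overline Q_T\cap Y^+)$. By Lemma~\ref{smallset}, its mean is at most $s/(2i)$. It is a $1$-Lipschitz function of $O_i(s)$ independent variables, so it exceeds $s/i$ with probability $e^{-\Omega_i(s)}$. Good windows have bounded size, so only boundedly many fields need to be distinguished here. By a union bound and \eqref{order}, with probability $1-e^{-\Omega_i(s)}$, all the containers $Q'=\overline Q\cup\overline U$ satisfy
\begin{equation}\label{knull}
\sum_T\nu_T(Q'_T\cap Y^+)\le k:=3s/i\qquad\text{over every field.}
\end{equation}

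\emph{Step 2: Decoding.} Fix $Y^+$, the ordering, $Q'$ and a prime field. Let $z$ be a cycle whose support is a circuit $S\subset Y^+$ with these data. We recover $S$ from a string of bits. We go through the tails in order, maintaining a space $V$ of chains that contains the part of $z$ in the earlier windows. To \emph{test} a linear functional on $V$ means the following. If it vanishes on $V$, do nothing. Otherwise, read a bit telling whether it vanishes on this part of $z$, and if so, replace $V$ by its kernel.

At $T$, test each coordinate of the syndrome. This reveals the support of $\partial_Tz_T$. We claim that $I_T=S_T\setminus Q'$ is exactly the set of $e\in W_T\setminus Q'$ all of whose $i$ ridges in $R_T$ belong to this support. Indeed, the faces of $I_T$ have no neighbors in $S_T$, so they have this property. If some $e\notin S$ had it, then $e$ would have two neighbors in $S_T$. They would lie in $Q\cup U$, forcing $e\in Q'$.

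Let $X_T$ consist of $I_T$ and the faces of $Q'_T\cap Y^+$ not adjacent to $I_T$. Then $S_T\subset X_T$. Replace $V$ by the space of all extensions of its elements to $X_T$ whose boundary vanishes on $R_T$. The dimension grows by at most $\nu_T(X_T)\le\nu_T(Q'_T\cap Y^+)$. After the last window, test all coordinates of $z$. This reveals $S$.

By \eqref{knull}, at most $k$ bits report a zero. At most $(i+1)s$ bits report a nonzero value. So the number of strings is $\exp(O(s\log i/i))$.

\emph{Step 3: Varying the field.} For a given string, the decoder makes at most $2N$ tests. Each compares the ranks of two matrices with entries $0,\pm1$ and at most $N$ columns. Run the decoder over $\mathbb Q$, stopping if the string runs out, and choose a maximal nonzero minor of each matrix encountered. Modulo any prime dividing none of these minors, the run is the same. So each string gives at most $N^3=e^{o(s)}$ outputs over all fields.
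\end{proof}

Call $Y$ \emph{clean} if, over every field, each circuit in $Y$ is elementary or giant, and the elementary circuits cover at most $N^{0.505}$ faces. Subsets of clean sets are clean. Call a random family $\Theta$ of sets \emph{sparse} if $\P(\Theta'\subset\Theta)\le3\cdot2^{-(m-2)|\Theta'|}$ for all $\Theta'$.

\begin{lemma}\label{clean}
Let $p=1/2+1/n$, and let $\Theta\subset\binom{[n+2]}{m+1}$ be sparse and independent of $Y_p$. Let $Y$ be obtained from $Y_p$ by adding all faces contained in members of $\Theta$. Then $Y$ is clean with probability $1-O(N^{-\gamma})$.
\end{lemma}
\begin{proof}
Let $s>m$, and let $\mathcal A$ be an event depending on at most $n^4s$ faces. Condition on the family $\Theta'$ of members of $\Theta$ that contain one of these faces. There are $e^{o(s)}$ possible families of size at most $\lceil s/\sqrt m\rceil$. Adding the facets of $\Theta'$ to $Y_p$ multiplies probabilities by at most $2^{(m+1)|\Theta'|}$. By sparseness,
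\[\P(Y\in\mathcal A)\le e^{o(s)}\big(\P(Y_p\in\mathcal A)+2^{-s}\big).\]
Apply this to each short circuit, and use Lemma~\ref{short}. The expected number of elementary circuits is at most $N^{1/2+o(1)}$, and that of the other short circuits is at most $N^{-1/4+o(1)}$. For $m^{3/2}<s\le N^{1-\gamma}$, apply it to the event that $\cR(B)\cap Y$ contains a circuit of size $s$. Then use Lemma~\ref{gap} and \eqref{backbone}.
\end{proof}

\section{The shadow is almost empty or almost everything}\label{secall}

\subsection{Two inequalities}

For $x\in[0,1]^E$, let $\E_x$ refer to the product measure with marginals $x$, and let $\psi(x)=\E_x\nu(Y)$. We identify scalars with constant vectors. Then $\nabla\psi(x)=\E_x1_F$, and the mixed second derivatives of $\psi$ are nonnegative.

\begin{lemma}\label{convex}
If $x_e,y_e\le1-\eta$ whenever $x_e\ne y_e$, then
\[\psi(y)\ge\psi(x)+\langle\nabla\psi(x),y-x\rangle-\|y-x\|_2^2/\eta .\]
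\end{lemma}
\begin{proof}
The sets $\cl(Y+e)\setminus\cl Y$, for $e\notin\cl Y$, partition $E\setminus\cl Y$ into \emph{parallel classes}. Let $K(e,e')$ be the probability that $e$ and $e'$ lie in a common class. Then $K$ is positive semidefinite and $K(e,e)\le1-x_e$. The Hessian of $\psi$ has zero diagonal, and its other entries are $K(e,e')/((1-x_e)(1-x_{e'}))$. So it is at least $-\operatorname{diag}(1/(1-x_e))$. Integrate along the segment from $x$ to $y$.
\end{proof}

Suppose that each coordinate of $x$ is either in $\{0,1\}$ or in $[1/3,2/3]$. Call the latter coordinates \emph{free}. Let $P_t$ be the operator that resamples each coordinate with probability $1-e^{-t}$. Let $\cI(Y)$ be the number of pairs $(b,e)$ of free faces with $\Delta_bF_e=1$.

\begin{lemma}\label{noise}
Let $g=\langle\varphi,1_F\rangle$, where $\varphi\in[-1,1]^E$ is supported on the free faces. For every function $u$ and every $0<\eta\le\infty$,
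\[\E_x[u(g-P_\eta g)]\le C\int_0^\eta\frac{e^{-t}}{\sqrt{1-e^{-t}}}\,\E_x\big[(N+\cI)^{3/4}(P_tu^2)^{1/2}\big]\,dt .\]
\end{lemma}
\begin{proof}
All sums below are over free faces. The left side equals
\[\int_0^\eta\sum_bx_b(1-x_b)\,\E_x[\Delta_bg\,\Delta_bP_tu]\,dt.\]
Bessel's inequality for the product measure $P_t(Y,\cdot)$ gives $\sum_b(\Delta_bP_tu)^2\le C\frac{e^{-2t}}{1-e^{-t}}P_tu^2$.

Write $g=g_1+g_2-g_3$, according to $1_F=1_{\cl Y}+1_{\cyc Y}-1_Y$. Differences in direction $b$ do not depend on $Y_b$. So in the term of $g_1$ we may insert the factor $(1-Y_b)/(1-x_b)$, and in the term of $g_2$ the factor $Y_b/x_b$. If the parallel classes contain $d_1,d_2,\dots$ free faces, then
\[\sum_{b\notin Y}(\Delta_bg_1)^2\le\sum d_k^3\le\Big(\sum d_k^2\Big)^{3/2}\le(N+\cI)^{3/2}.\]
Dually, the sets $\cyc Y\setminus\cyc(Y-b)$ for $b\in\cyc Y$ partition $\cyc Y$, so the same bound holds for $\sum_{b\in Y}(\Delta_bg_2)^2$. Also $\sum_b(\Delta_bg_3)^2\le N$. Apply the Cauchy--Schwarz inequality.
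\end{proof}

\subsection{Inhomogeneous densities}

Call $x$ \emph{regular} if $\|x-\frac12\|_\infty\le N^{-0.2}$ and $\E_x\cI\le N^{1.32}$. Since $\frac d{dt}\|\nabla\psi(x+t)\|_1=\E_{x+t}\cI$, within this cube the point $x+t$ is regular for some $t$ in every interval of length $N^{-0.32}$. Fix $\delta$ with $D_\delta\le N^{0.001}$, and write $\Pi=\Pi_\delta$.

\begin{lemma}\label{pure}
Let $x$ be regular and $a=\nabla\psi(x)$. If $\|a\|_1\ge N^{0.995}$, then $W=\{e:a_e>1/2\}$ satisfies
\[\|a-1_W\|_1=o(|W|),\qquad\cE(W)=o(|W|),\qquad|W|\ge N^{1-o(1)}.\]
Otherwise, $\psi(x)\le N^{0.6}$.
\end{lemma}
\begin{proof}
Lemma~\ref{noise} with $\eta=\infty$ gives $\E_x|\langle\varphi,1_F-a\rangle|\le CN^{0.99}$. Apply this to the rescaled rows of $\Pi$:
\[\E_x\|\Pi(1_F-a)\|_2^2\le\E_x\|\Pi(1_F-a)\|_1\le CN^{0.991}.\]
Lemma~\ref{smooth} and \eqref{shortprob} give $\E_x\cE(F)\le o(\|a\|_1)+N^{0.6}$. So in the first case, \eqref{spec} gives
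\[\sum a_e(1-a_e)=\E_x\|1_F-a\|_2^2=o(\|a\|_1).\]
Hence $\E_x|F\triangle W|=\|a-1_W\|_1=o(|W|)$, and therefore $\cE(W)=o(|W|)$. The bound on $|W|$ follows from \eqref{sse}.

In the second case, Markov's inequality shows that a giant circuit exists with probability $o(1)$. By Lemma~\ref{clean}, $\nu(Y)\le N^{0.505}$ with probability $1-o(1)$. As $\nu$ is $1$-Lipschitz, its variance is at most $N$, and the claim follows.
\end{proof}

\begin{lemma}\label{rigid}
If $\|y-\frac12\|_\infty\le N^{-0.3}$ and $\sum y_e=N/2$, then $\psi(y)\le2N^{0.68}$.
\end{lemma}
\begin{proof}
By \eqref{dual}, $\nabla\psi(\frac12)=\frac12$. At a regular constant vector in $[\frac12-N^{-0.32},\frac12]$, the set $W$ is empty, so the second case of Lemma~\ref{pure} applies. Hence $\psi(\frac12)\le2N^{0.68}$.

We claim that no regular $x$ with $\|x-\frac12\|_\infty\le N^{-1/4}$ satisfies $N^{0.995}\le\|\nabla\psi(x)\|_1\le N/2$. This suffices. Indeed, take a regular $x=y+t$ with $0\le t\le N^{-0.32}$. Apply the claim and Lemma~\ref{pure} either to $Y$ or to $Y^\vee$. By \eqref{dual}, either $\psi(x)\le N^{0.6}$ or $\psi(x)-tN\le N^{0.6}$, and $\psi(y)\le\psi(x)$.

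To prove the claim, we shrink $W$ repeatedly. Suppose that $x$ is regular and falls under the first case of Lemma~\ref{pure}, that $|W|\le0.6N$, and that $\|x-\frac12\|_\infty\le r$, where $N^{-1/4}\le r\le N^{-0.23}$.

First, there is a permutation $\sigma$ of $[n]$ with $0.1\le|W\cap\sigma W|/|W|\le0.9$. Otherwise, the permutations for which this ratio exceeds $0.9$ form a subgroup $H$. Since $\cE(W)=o(|W|)$, almost all transpositions lie in $H$. So $H$ contains all transpositions within some set of $n-o(n)$ vertices. For any other vertex $v$, by averaging, some $w$ in this set is such that $(v\,w)$ fixes at least a third of the faces of $W$. Then $(v\,w)\in H$. Thus $H$ contains all permutations. This is impossible, since the average ratio is $|W|/N\le0.6$.

Let $U=W\cap\sigma W$ and $s=200r$. For $X\subset E$, put $y_X=\frac12+s1_X-100s1_{E\setminus X}$. The function $X\mapsto\psi(y_X)$ is supermodular, invariant under permutations of $[n]$, and at most $\psi(\frac12)+s|X|$. Note that $N^{0.68}$ and $s^2N$ are $o(s|W|)$. Lemma~\ref{convex} at $x$ gives $\psi(y_W)\ge0.99s|W|$. Therefore
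\[\psi(y_U)\ge1.98s|W|-s|W\cup\sigma W|-\psi(\tfrac12)\ge0.07s|W| .\]
Take a regular $x'=y_U+t$ with $0\le t\le N^{-0.32}$, and let $a'=\nabla\psi(x')$. Lemma~\ref{convex}, applied from $x'$ to $\frac12$, gives
\[\sum_{e\in U}a'_e-100\sum_{e\notin U}a'_e\ge0.05|W| .\]
So $0.05|W|\le\|a'\|_1\le1.01|U|$. Thus $x'$ again falls under the first case of Lemma~\ref{pure}, its set $W'$ satisfies $|W'|\le0.92|W|$, and $\|x'-\frac12\|_\infty\le10^5r$.

If the claim fails, start from $r=N^{-1/4}$ and repeat this $\lfloor10^{-3}\log N\rfloor$ times. We reach a set of size $N^{1-\Omega(1)}$, contradicting Lemma~\ref{pure}.
\end{proof}

\subsection{Tilted measures}

Let $|Z|\le N^{0.55}$. Let $\P_Z$ be the uniform measure on the sets $Y$ with a prescribed intersection with $Z$. Put $\lambda=N^{-0.499}$. A \emph{tilt} is a probability measure $\mu=\theta\P_Z$ such that changing one free face changes $\log\theta$ by at most $\lambda$.

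\begin{lemma}\label{allnothing}
For every tilt $\mu$, we have $\E_\mu\min(|F|,N-|F|)\le N^{0.995}$.
\end{lemma}
\begin{proof}
Under $\mu$, we have $|p_b-\frac12|\le\lambda$ for all free $b$. So $\mu$ and $\P_Z$ can be coupled at expected Hamming distance at most $\lambda N$. By \eqref{parts}, the expected number of free pivotal faces of any monotone event is then $O(\lambda N)$. In particular, $\E_\mu\cI=O(N^{1.501})$.

Let $\eta=N^{-0.27}$ and $s=N^{-0.3}$. Take a vector in $[-1,1]^E$ with sum zero, let $\varphi$ be its restriction to the free faces, and let $g=\langle\varphi,1_F\rangle$.

For $t\le\eta$, exposing the coordinates one at a time gives $P_t\theta^2\le(1+4\lambda^2t)^N(P_t\theta)^2\le2(P_t\theta)^2$. Moreover, $P_t\theta$ is again the density of a tilt. So Lemma~\ref{noise}, with $u=\theta\operatorname{sgn}(g-P_\eta g)$, gives
\[\E_\mu|g-P_\eta g|\le C\sqrt\eta\,(N^{1.501})^{3/4}\le CN^{0.991}.\]

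Let $x$ be the vector of marginals of $\P_Z$, and let $z=e^{-\eta}1_Y+(1-e^{-\eta})x$. Then $P_\eta g=\langle\varphi,\nabla\psi(z)\rangle$. Since $\psi\ge0$, Lemma~\ref{convex} gives
\[s|P_\eta g|\le\psi(z+s\varphi)+\psi(z-s\varphi)+Cs^2N/\eta .\]
By multilinearity, the $\P_Z$-mean of $\psi(z\pm s\varphi)$ is $\psi(x\pm s\varphi)$. This is at most $2N^{0.68}+|Z|$ by Lemma~\ref{rigid}. Passing to $\mu$ adds at most $\lambda N$. Hence $\E_\mu|P_\eta g|\le CN^{0.98}$, and so $\E_\mu|g|\le CN^{0.991}$.

Let $\Pi'$ be $\Pi$ minus the projection onto the constants. Applying the last bound to the rescaled rows of $\Pi'$, we get $\E_\mu\|\Pi'1_F\|_2^2\le CN^{0.992}$. On the decreasing event $\cH=\{|F|\le N/2\}$, \eqref{spec} gives
\[|F|/2\le\cE(F)/\delta+\|\Pi'1_F\|_2^2 .\]
By \eqref{shortprob}, short circuits contribute at most $0.52^mN+n^2|Z|$ to $\E_\mu|F|$. So Lemma~\ref{smooth} gives $\E_\mu[\cE(F);\cH]\le\frac\delta4\E_\mu[|F|;\cH]+N^{0.6}$. Thus $\E_\mu[|F|;\cH]\le CN^{0.992}$. Apply the same argument to $Y^\vee$.
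\end{proof}

\section{Excluding torsion -- The proofs of Theorem~\ref{thm1} and Theorem~\ref{thm2}}\label{sector}

\subsection{All primes at once}

\begin{lemma}\label{allprimes}
Let $Y$ have law $\P_Z$, and let $\zeta=N^{-\gamma}+\P_Z(Y\text{ or }Y^\vee\text{ is not clean})$. With probability $1-O(\zeta)$, one of $Y$ and $Y^\vee$ has only elementary circuits over all fields.
\end{lemma}
\begin{proof}
\emph{Step 1: No prime has large torsion rank.} Let $k=\lceil N^{1/2-3\gamma}\rceil$. For a prime $q$, let $\mathcal B_q$ be the event that $t_q(Y)>k$ and both $Y$ and $Y^\vee$ are clean. Suppose that it is nonempty, and let $d(\cdot)$ be the Hamming distance from it.

If $Y'$ is within distance $k$ of $Y\in\mathcal B_q$, then $Y\cap Y'$ is clean and $t_q(Y\cap Y')>0$. So $Y'$ contains a giant circuit over $\mathbb F_q$, and by duality so does $(Y')^\vee$. Thus $d\le k$ implies $\min(|F|,N-|F|)>N^{1-\gamma}$ over $\mathbb F_q$. Apply Lemma~\ref{allnothing} with $\theta$ proportional to $e^{-\lambda d}$. We get
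\[\tfrac12\le\mu(d>k)\le e^{-\lambda k}/\P_Z(\mathcal B_q),\qquad\text{so}\qquad\P_Z(\mathcal B_q)\le e^{-N^{0.0008}} .\]

Let $N'=N-|Z|$, and let $v_l$ be the measure of a Hamming ball of radius $l$ in $\{0,1\}^{N'}$. Choose $l$ with $v_l\le\P_Z(\mathcal B_q)<v_{l+1}$. Then $l\le N'/2-N^{0.5003}$. For $h\le l+k$, we have $v_{h+1}/v_h\ge\frac{N'-h}{h+1}\ge1+N^{-0.4997}$. Harper's isoperimetric theorem~\cite{Har} now gives
\[\P_Z(t_q>0)\ge\P_Z(d\le k)\ge v_{l+k}\ge N^3v_{l+1}\ge N^3\,\P_Z(\mathcal B_q).\]
Since $\sum_q\P_Z(t_q>0)\le N^2$, we conclude that $\sum_q\P_Z(\mathcal B_q)\le1/N$.

\emph{Step 2: Sprinkling.} Let $u=N^{-1/2-\gamma}$, and let $Y^+\supset Y$ have density $\frac12+u$ on the free faces. The laws of $Y$ and $Y^+$ are at total variation distance $O(N^{-\gamma})$. Hence, with probability $1-O(\zeta)$, the set $Y^+$ is clean, $t_q(Y^+)\le k$ for all $q$, and $Y^+$ contains a giant circuit over $\mathbb Q$ only if $Y$ does. The last assertion uses that containing such a circuit is an increasing event.

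Condition on a clean $Y^+$ with all $t_q(Y^+)\le k$ and no giant circuit over $\mathbb Q$. Let $L$ be the union of its elementary circuits, so that $\nu_{\mathbb Q}(Y^+)=\nu_{\mathbb Q}(L)$. Restrict the $\mathbb F_q$-cycles of $Y^+$ to $E\setminus L$. The resulting space has dimension
\[\nu_{\mathbb F_q}(Y^+)-\nu_{\mathbb F_q}(L)\le t_q(Y^+)\le k,\]
so it is nonzero for at most $N^2$ primes. The support of a cycle is a union of circuits, so each nonzero vector in this space is nonzero on at least $N^{1-\gamma}/2$ free faces.

We obtain $Y$ by deleting each free face of $Y^+$ independently with probability at least $u$. This dominates $k$ rounds of deletion with probability $u/k$. Consider the subspace of vectors vanishing on all deleted faces. While it is nonzero, each round lowers its dimension, except with probability $\exp(-N^\gamma/4)$. So, except with probability $N^2k\exp(-N^\gamma/4)$, it ends up zero for every $q$. In that case $Y$ has no giant circuit over any field.

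Thus, up to probability $O(\zeta)$, if $Y$ has no giant circuit over $\mathbb Q$, then it has only elementary circuits over all fields. The same holds for $Y^\vee$. By Lemma~\ref{allnothing} with $\theta=1$, both have giant circuits over $\mathbb Q$ with probability $O(N^{-\gamma})$.
\end{proof}

\textbf{Finishing the proof of Theorem~\ref{thm2}:}

Let $Y=Y_{1/2}$, and let $X(Y)$ count the simplex boundaries in $Y$. The expected number of the other elementary circuits is at most $Nn^24^{-m}\le n^2$, and $\operatorname{Var}X\le\E X+n^2\le\sqrt N$. Two simplex boundaries sharing a face yield one of these other circuits. So with probability $1-O(N^{-0.1})$, if $Y^\vee$ has only elementary circuits, then
\[N/2-|Y|=\nu(Y^\vee)-\nu(Y)\le X(Y^\vee)-X(Y)+N^{0.3}\le N^{0.4}.\]
By Lemmas~\ref{clean} and~\ref{allprimes}, it follows that with probability only $O(N^{-\gamma})$, we have $|Y|<N/2-N^{0.4}$ and $Y$ has a non-elementary circuit over some field.

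Let $t_0=\lfloor N/2-N^{1/2-\gamma/2}\rfloor$. Then $\P(t_0\le|Y|<N/2-N^{0.4})=\Omega(N^{-\gamma/2})$. By monotonicity, $Y(t_0)$ has a non-elementary circuit over some field with probability $O(N^{-\gamma/2})$. This proves (a) with $c=\gamma/2$. Part (b) follows by applying (a) to the process and to its dual. \qed

\subsection{The uniform complex}

Let $n\in\{2m-1,2m\}$. We say that $Y$ \emph{has sparse defects} if $Y=(Y_{1/2}\cup Z_1)\setminus Z_0$, where
\begin{itemize}
\item $Z_1$ consists of the faces contained in members of a sparse family $\Theta_1\subset\binom{[n+2]}{m+1}$;
\item $Z_0$ consists of the faces containing members of a sparse family $\Theta_0$ of ridges;
\item $(\Theta_0,\Theta_1)$ is independent of $Y_{1/2}$, $Z_0\cap Z_1=\emptyset$ and $|Z_0\cup Z_1|\le N^{0.51}$.
\end{itemize}
The two extra vertices allow us to pass to induced subcomplexes.

\begin{lemma}\label{defects}
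If $Y$ has sparse defects, then with probability $1-O(N^{-\gamma})$, we have $t_q(Y)=0$ for all $q$. If $n=2m-1$, the same holds simultaneously for all subsets of $Y$.
\end{lemma}
\begin{proof}
If $n=2m$, apply Lemma~\ref{clean} to $Y$ and $Y^\vee$, and apply Lemma~\ref{allprimes} conditionally on $(\Theta_0,\Theta_1)$.

If $n=2m-1$, add a new vertex, which creates $N$ new faces. Fix each of them to be absent with probability $N^{-0.47}$, and include each of the others with probability $1/2$. Lemmas~\ref{clean} and~\ref{allprimes} apply as before to the resulting set $\hat Y\supset Y$. With probability $1-O(N^{-\gamma})$, we have $\nu(\hat Y^\vee)\ge N-|\hat Y|\ge N^{0.52}$, so the clean set $\hat Y^\vee$ has a giant circuit. Hence it is $\hat Y$ that has only elementary circuits.
\end{proof}

\textbf{Finishing the proof of Theorem~\ref{thm1}:}

Now $n$ is arbitrary. For $m\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$, let $\Theta_1$ be the family of $(m+1)$-sets in $\cK_n$, and let $\Theta_0$ be the family of $(m-1)$-sets not in $\cK_n$. Let $\Omega_m$ be the following event:
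\begin{itemize}
\item $\cK_n$ contains all sets of size at most $m-2$, and no set of size at least $m+2$;
\item $\Theta_0$ and $\Theta_1$ have $O(2^{n/2})$ members;
\item in each of the two families, every member has symmetric difference of size $2$ with at most one other member.
\end{itemize}
Korshunov's structure theorem~\cite{Kor}, applied to $\cK_n$ and to its Alexander dual, says that some $\Omega_m$ occurs with probability $1-o(1)$. See also~\cite{Sap,MP,JMP}. By duality, each $\Omega_m$ has probability at least $1/3$.

Condition on $\Omega_m$, and let $Y$ be the family of $m$-sets in $\cK_n$. Given $\Theta_0$ and $\Theta_1$, the faces that they do not force are independent and uniform. Both families are sparse. Indeed, each member of $\Theta_1$ has $m$ facets that lie in no other member. If $\Theta'\subset\Theta_1$, we may delete $\Theta'$ together with any subset of these facets. This gives $2^{m|\Theta'|}$ complexes, each of which determines the original one. So $\P(\Theta'\subset\Theta_1\mid\Omega_m)\le3\cdot2^{-m|\Theta'|}$. Dually, $\P(\Theta'\subset\Theta_0\mid\Omega_m)\le3\cdot2^{-(n-m)|\Theta'|}$.

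Apply Lemma~\ref{defects} to $Y\cap\binom Um$ for the $O(n^2)$ sets $U$ of size $2m-1$ or $2m$. If $n=2m+1$, apply it also to $Y^\vee$. With probability $1-o(1)$, we obtain that for every $U\subset[n]$, the rank of the boundary map on $Y\cap\binom Um$ does not depend on the field.

The same is true for the other boundary maps of the subcomplex induced on $U$. On $(m+1)$-sets the map is injective, by the private facets above. The layers below size $m-1$ are complete. If $|U|>m$, every missing $(m-1)$-subset of $U$ lies in an $m$-subset of $U$ whose other ridges are all present. So the map on $(m-1)$-sets has the same image as in the full simplex. If $|U|\le m$, the $(m-1)$-sets are facets of a single simplex, and the claim is clear. This proves (b).

In particular, $\cK_n$ is simply connected, and its reduced homology is free and concentrated in degrees $m-2$ and $m-1$. By~\cite[Proposition 4C.1]{Hat}, it is homotopy equivalent to a wedge of $(m-2)$-spheres with $(m-1)$-cells attached by homologically trivial maps. These maps are null-homotopic by the Hurewicz theorem, which proves (a). \qed

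\medskip
\textbf{Open question:}

Does a torsion burst occur inside the window of Theorem~\ref{thm2}, and if so, does it follow the Cohen--Lenstra distribution?

\end{document}
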